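# Rationality of the Universal Abelian Variety of Dimension 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the universal principally polarized abelian fourfold is rational over $\mathbb Q$, and that the moduli stack of such fourfolds is stably rational over $\mathbb Q$. It follows that every principally polarized abelian fourfold over $\mathbb F_p$ lifts to $\mathbb Q$.

**§0.** Let $\mathscr A_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$, and let $A_g$ be its coarse space. Denote by $X_g$ the coarse moduli variety of pairs $(A,a)$ with $a\in A$. It is birational to the universal abelian variety over $\mathscr A_g$, and it is the boundary of Mumford's partial compactification of $A_{g+1}$. Denote by $E_g$ the coarse moduli variety of pairs $(A,l)$, where $l$ is a line in $\operatorname{Lie}A$.

Over $\mathbb C$ the variety $A_g$ is rational for $g\le3$ and unirational exactly for $g\le5$ (see [13, §2] for references). Unirationality of $A_4$ is due to Clemens [4]. Verra [16] proved that $X_4$ is unirational and asked for which $g$ the variety $X_g$ is rational. Farkas and Verra [9] proved that $X_5$ is unirational. Loughran and Sankaran [13] showed that $A_4$ and $A_5$ are unirational over $\mathbb Q$, that $\mathscr A_3$ satisfies weak approximation, and hence that principally polarized abelian threefolds lift from $\mathbb F_p$ to $\mathbb Q$. They left weak approximation for $\mathscr A_4$ open [13, §1.4]. We answer both questions in dimension 4.

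**Theorem 0.1.** *The varieties $X_4$ and $E_4$ are rational over $\mathbb Q$.*

**Corollary 0.2.**

1. *The stack $\mathscr A_4$ is stably rational over $\mathbb Q$: the total space of the dual of its Hodge bundle is birational to $\mathbb A^{14}_{\mathbb Q}$.*
2. *The stack $\mathscr A_4$ satisfies weak approximation over every number field $K$.*
3. *Given principally polarized abelian fourfolds over the residue fields of finitely many primes of $K$, there is one over $K$ that has good reduction at these primes and reduces to the given ones.*

The generic fibre of $E_4\to A_4$ is a nontrivial Severi–Brauer variety. We therefore make no claim about stable rationality of the coarse space $A_4$.

We shall construct a symplectic space $V$ of dimension 10, a fourfold $Y\subset\mathbb PV$, and a finite group $\Gamma\subset PGL(V)$ preserving $Y$. Let $Z$ be the variety of pairs formed by a point of $Y$ and a Lagrangian subspace containing it. Let $Z_0\subset Z$ be the divisor on which the subspace contains a tangent line to $Y$ at that point.

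**Theorem 0.3.** *$\mathbb Q(X_4)\simeq\mathbb Q(Z)^\Gamma$ and $\mathbb Q(E_4)\simeq\mathbb Q(Z_0)^\Gamma$.*

We define $Y$ in §1. In §2 we define $\Gamma$ and show that the two fields of invariants are rational (Proposition 2.3), so that Theorem 0.1 follows from Theorem 0.3. In §3 we attach nodal Prym curves to points of $Z$ and cuspidal ones to points of $Z_0$. In §4 we show that $\Gamma$ does not change their Prym varieties. Theorem 0.3 and Corollary 0.2 are proved in §5. A local lemma is postponed to §6.

The main inputs are Donagi's tetragonal construction [6] and the degree 27 of the Prym map in genus 6 [7]. Donagi and Izadi had already attached a cubic surface to a general point of $X_4$ ([6, (4.9)], [12]). The use of the quintic del Pezzo surface for curves of genus 6 follows [15] and [9]. For Lagrangian degeneracy loci see [8]. The parametrization of cubic surfaces by a torus of type $D_4$ goes back to Cayley and Naruki [14]. The variety $Y$ is presumably the model of marked cubic surfaces studied in [1], but we do not need this.

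All the varieties and maps in Theorem 0.3 are defined over $\mathbb Q$. Birationality can be tested over $\mathbb C$, and there we make the geometric arguments.

**§1.** We begin with the variety $Y$.

Let $S=\overline M_{0,5}$ be the quintic del Pezzo surface, and let $S^\circ=M_{0,5}$ be the complement of its ten lines. Represent the marked points by vectors $p_0,\dots,p_4$ in a plane. Let $V_i$ be the dual of the 2-dimensional space of $SL_2$-invariants that are multilinear in the four vectors $p_j$, $j\ne i$. Evaluation gives a vector $v_i(p)\in V_i$, and the lines $\langle v_i(p)\rangle$ define the five conic bundles $f_i:S\to\mathbb PV_i$. Together these embed $S$. Their fibre classes satisfy $\varphi_i\cdot\varphi_j=1$ for $i\neq j$, and $\sum\varphi_i=-2K_S$. Put
$$V=\bigoplus_{i=0}^4V_i,\qquad F_x=\bigoplus_{i=0}^4 f_i(x)\subset V\quad(x\in S).$$
The spaces $F_x$ form a bundle $F=\bigoplus\mathcal O(-\varphi_i)$.

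The group $S_5=\operatorname{Aut}S$ acts on $V$, and the stabilizer of $i$ acts on $\Lambda^2V_i$ by the sign character. Hence there is a symplectic form $\omega=\sum\omega_i$ on $V$ that every permutation multiplies by its sign. Each $F_x$ is Lagrangian.

For calculations take $p_0=\infty$, regard $p_1,\dots,p_4$ as numbers, and write $(ij)=p_i-p_j$. Let $U$ be the space of triples with sum zero, with the form $\omega_U((a,b,c),(a',b',c'))=ab'-a'b$. Identify $V_0$ with $U$ so that $v_0$ becomes
$$v=\big((12)(34),\ (13)(42),\ (14)(23)\big).$$
Identify $V_i$ with $V_0$ by the transposition of $0$ and $i$. Then
$$v_i=\partial v/\partial p_i\quad(1\le i\le4),\qquad V=U\oplus(U\otimes\mathbb Q^4),\qquad\omega=-\omega_U\oplus\omega_U^{\oplus4}.$$

For $k=\sum k_i\in F_x$ define a covector $\delta_k\in T_x^*S$ by $\delta_k(\xi)=\omega(k,\partial_\xi\tilde k)$. Here $\tilde k$ is any local section of $F$ through $k$; the choice does not matter, because $F_x$ is Lagrangian. We have $\delta_k=\sum\delta_{k_i}$. If $x\in S^\circ$ and $k_i\neq0$, then $\delta_{k_i}$ is a nonzero multiple of $df_i$.

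Let $F^\circ\subset V$ be the smooth 7-fold of vectors $k\in F_x$ with $x\in S^\circ$ and all $k_i\ne0$. Put
$$\hat Y=\{k\in F^\circ:\delta_k=0\},$$
and let $Y\subset\mathbb PV$ be the closure of $\mathbb P\hat Y$.

**Lemma 1.1.** *A vector $k=\sum\kappa_iv_i(p)\in F^\circ$ lies in $\hat Y$ if and only if there is a binary quadratic form $g$ with $\kappa_i^2=g(p_i)$ for $0\le i\le4$.*

*Proof.* Let $1\le i,j\le4$, $i\ne j$, and $v_{ij}=\partial v_i/\partial p_j$. One finds
$$\omega_U(v,v_1)=(23)(24)(34),\qquad\omega_U(v_2,v_{21})=(34).$$
By $S_4$-symmetry, $\omega_U(v_i,v_{ij})=\omega_U(v,v_j)/\prod_{l\neq0,i,j}(il)$. So $\delta_k(\partial/\partial p_j)=0$ means
$$\sum_{i\ne0,j}\frac{\kappa_i^2}{\prod_{l\ne0,i,j}(il)}=\kappa_0^2 .$$
The left side is the leading coefficient of the quadratic polynomial taking the values $\kappa_i^2$ at the three points $p_i$, $i\neq0,j$. Any two of these four polynomials agree at two points. They therefore coincide when their leading coefficients are equal. ∎

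For a general point of $\hat Y$ we can normalize $p_0=\infty$, $g(z)=z^2-4$ and $\kappa_0=1$. Then $p_i=2\cosh\theta_i$ and $\kappa_i=2\sinh\theta_i$ for $1\le i\le4$. Thus $Y$ is irreducible and is parametrized by
$$k(\theta)=\Big(v,\frac{\partial v}{\partial\theta_1},\dots,\frac{\partial v}{\partial\theta_4}\Big).\tag{1.1}$$
The cone $\hat Y$ is stable under change of sign of any component $k_i$, so it spans $V$.

Let $k\in\hat Y\cap F_x$. The covectors $\delta_{k_i}$ span $T^*_xS$. Hence $\hat Y$ is smooth of dimension 5, and smooth over $S^\circ$. Its tangent space $T_k$ satisfies
$$T_k\cap F_x=\Big\{\sum c_ik_i:\sum c_i\delta_{k_i}=0\Big\},\qquad T_kF^\circ=T_k+F_x.\tag{1.2}$$
The 1-form $\omega(k,dk)$ vanishes on $\hat Y$ by definition. So does its differential, and therefore $T_k$ is Lagrangian.

**§2.** Next we define $\Gamma$ and study its invariants.

Let $\Gamma_0\subset PGL(V)$ be generated by $S_5$ and the changes of sign of the summands $V_i$. It has order $2^4\cdot120=1920$ and preserves $Y$. Put
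$$H=\frac12\begin{pmatrix}1&1&1&1\\1&1&-1&-1\\1&-1&1&-1\\1&-1&-1&1\end{pmatrix},\qquad\tau=1_U\oplus(1_U\otimes H).$$
Since $H$ is an orthogonal involution, $\tau$ preserves $\omega$.

The coordinate $(12)(34)$ of $v$ equals $16\prod\sinh(\lambda/2)$, where $\lambda$ runs over the four forms $\theta_1\pm\theta_2$, $\theta_3\pm\theta_4$. The matrix $H$ permutes these forms. It also permutes the forms $\theta_1\pm\theta_3$, $\theta_2\pm\theta_4$. Hence $v(H\theta)=v(\theta)$, and (1.1) gives
$$k(H\theta)=\tau\,k(\theta).\tag{2.1}$$
Thus $\Gamma=\langle\Gamma_0,\tau\rangle$ preserves $Y$. It acts faithfully on $Y$, because $Y$ is irreducible and spans $\mathbb PV$.

Let $M$ be the moduli variety of cubic surfaces, and $M'$ that of cubic surfaces with a line.

**Lemma 2.1.** *$Y/\Gamma_0$ is birational to $M'$ over $\mathbb Q$.*

*Proof.* By Lemma 1.1, $Y/\Gamma_0$ is birational to the moduli variety of configurations on $\mathbb P^1$ consisting of five unordered points and a further unordered pair, the zeros of $g$.

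A line on a cubic surface also gives such a configuration. The planes through the line cut out a pencil of conics, of which five are singular and two are tangent to the line. A general surface with a line can be written as
$$w_0u_0^2+w_1u_1^2+2\alpha w_1^2u_0+2\beta w_0^2u_1+c(w_0,w_1)=0,$$
the line being $w_0=w_1=0$. The pair is given by $w_0w_1=0$, and the five points by
$$w_0w_1c-\alpha^2w_1^5-\beta^2w_0^5=0.$$
The configuration determines $(c,\alpha^2,\beta^2)$ up to a common factor, and hence determines the surface with its line. Both moduli varieties are irreducible of dimension 4. ∎

**Lemma 2.2.** *$|\Gamma|=27\cdot1920$ and $\mathbb Q(Y)^\Gamma=\mathbb Q(M)$.*

*Proof.* Put $\chi_1=\sum_{i=1}^4p_i$ and $\chi_4=4+\sum_{1\le i<j\le4}p_ip_j$. Let $\chi_2$ and $\chi_3$ be the sums of the terms $\exp\frac12(\pm\theta_1\pm\theta_2\pm\theta_3\pm\theta_4)$ with an even and an odd number of minus signs respectively. Consider the cubic surface
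$$z_1z_2z_3+z_1^2+z_2^2+z_3^2-\chi_1z_1-\chi_2z_2-\chi_3z_3+\chi_4=0\tag{2.2}$$
and the line at infinity common to the planes $z_1=z$.

The residual conic is tangent to this line for $z=\pm2$. It is singular for $z=\infty$ and at the roots of
$$(z^2-4)(z^2-\chi_1z+\chi_4)-\chi_2\chi_3z+\chi_2^2+\chi_3^2.$$
This polynomial is $\prod_{i=1}^4(z-p_i)$. Indeed, the two have the same three leading coefficients and the same values $(\chi_2\mp\chi_3)^2$ at $z=\pm2$. So (2.2) is the surface attached to $k(\theta)$ by Lemma 2.1.

The substitution $\theta\mapsto H\theta$ interchanges $\chi_1$ and $\chi_2$, and fixes $\chi_3$ and $\chi_4$. By (2.1) the map $Y\dashrightarrow M$ is $\Gamma$-invariant. In particular $\Gamma$ is finite. As $\tau\notin\Gamma_0$, we get
$$\mathbb C(M)\subset\mathbb C(Y)^\Gamma\subsetneq\mathbb C(M').$$
The extension $\mathbb C(M')/\mathbb C(M)$ has degree 27. It has no intermediate fields, since the monodromy group $W(E_6)$ of the 27 lines [11] acts primitively on them. Hence $\mathbb C(Y)^\Gamma=\mathbb C(M)$, which gives both assertions. ∎

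Let $Y^\circ$ be the intersection of the $\Gamma$-translates of $\mathbb P\hat Y$. Define
$$Z=\{(k,L):\langle k\rangle\in Y^\circ,\ L\subset V\text{ Lagrangian},\ k\in L\},$$
$$Z_0=\{(k,L)\in Z:\dim L\cap T_k\ge2\},$$
with $k$ taken up to a scalar. The variety $Z$ is smooth and irreducible of dimension 14, and $Z_0$ is a prime divisor. A general point of $Z_0$ is obtained by choosing a general $k$, a general plane $\Lambda$ with $k\in\Lambda\subset T_k$, and a general Lagrangian subspace $L\supset\Lambda$. Then $L\cap T_k=\Lambda$.

**Proposition 2.3.** *The fields $\mathbb Q(Z)^\Gamma$ and $\mathbb Q(Z_0)^\Gamma$ are purely transcendental over $\mathbb Q$.*

*Proof.* A general cubic surface has a unique Sylvester form $\sum_1^5c_iz_i^3=\sum_1^5z_i=0$ [5, §9.4]. So $M$ is birational over $\mathbb Q$ to $\mathbb P^4/S_5$, which is rational.

The bundle $\operatorname{Hom}(\langle k\rangle,k^\perp/\langle k\rangle)$ on $Y^\circ$ is $\Gamma$-linearized, since scalar matrices act trivially on it. It carries a symplectic form with values in a linearized line bundle. By Galois descent its generic fibre comes from an 8-dimensional symplectic space over $\mathbb Q(Y)^\Gamma=\mathbb Q(M)$. The field $\mathbb Q(Z)^\Gamma$ is the function field of the Lagrangian Grassmannian of this space. Such a Grassmannian is rational over any field.

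In the same way, the variety of pairs $(k,\Lambda)$ descends to $\mathbb P^3$ over $\mathbb Q(M)$. Over its function field, $Z_0$ descends birationally to the Lagrangian Grassmannian of a 6-dimensional symplectic space. ∎

**§3.** Now we attach Prym curves to the points of $Z$.

Let $(k,L)\in Z$, and let $y\in S^\circ$ be the point with $k\in F_y$. The determinant of the map $L\otimes\mathcal O_S\to V/F$ is a section of $-2K_S$. Denote its zero scheme by $C_0=C_0(L)$. It consists of the points $x$ with $L\cap F_x\neq0$.

**Lemma 3.1.** *Let $(k,L)$ be a general point of $Z$ or of $Z_0$.*

1. *We have $\dim L\cap F_x\le1$ for all $x$. The curve $C_0$ is smooth away from $y$. At $y$ it has a node in the case of $Z$, and an ordinary cusp in the case of $Z_0$.*
2. *The lines $L\cap F_x$ form a line bundle $N$ on $C_0$. The map $w\mapsto\delta_w$ identifies $N^{\otimes2}$ with the conormal sheaf $\mathcal O_{C_0}(-C_0)$.*
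3. *In the case of $Z_0$, let $s$ be a local parameter on the normalization at the point over $y$. Then $N$ has a local generator*
$$k+s^2\nu+s^3\mu+O(s^4)$$
*with $k,\nu,\mu$ linearly independent, $L\cap T_k=\langle k,\nu\rangle$ and $\mu\in T_k+F_y$.*

We defer the proof to §6.

The blow-up of $S$ at $y$ is a quartic del Pezzo surface $\Sigma\subset\mathbb P^4$. The strict transform $C$ of $C_0$ is a smooth member of $|-2K_\Sigma|$. It is therefore a connected canonical curve of genus 5, cut out by three quadrics. Let $p,q\in C$ be the points over $y$, so that $p=q$ in the cuspidal case.

The dualizing sheaf is $K_{C_0}=-K_S|_{C_0}$. By Lemma 3.1(2), the line bundle $\eta_0=N\otimes K_{C_0}$ has trivial square. Let $\eta$ be its pull-back to $C$. Since $V/F=F^*=\bigoplus\mathcal O(\varphi_i)$, we have an exact sequence
$$0\to L\otimes\mathcal O_S\to\bigoplus\mathcal O(\varphi_i)\to N^*\to0.\tag{3.1}$$
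It gives $H^0(K_{C_0}\otimes\eta_0)=H^0(N^*)=V/L=L^*$. The sections vanishing at $y$ form the space $H^0(K_C\otimes\eta)$, so
$$H^0(K_C\otimes\eta)=(L/\langle k\rangle)^*.\tag{3.2}$$
This space has dimension 4, and hence $\eta$ is nontrivial.

Let $R'$ be the moduli variety of irreducible one-nodal curves of arithmetic genus 6 with a 2-torsion line bundle that is nontrivial on the normalization. Its closure is the boundary divisor $\Delta_0'$ of the Prym moduli space $\overline R_6$. Let $R_{5,1}$ be the moduli variety of pointed Prym curves of genus 5. These varieties are irreducible, of dimensions 14 and 13.

**Lemma 3.2.** *The maps*
$$Z/\Gamma_0\dashrightarrow R',\quad(k,L)\mapsto(C_0,\eta_0),\qquad\quad Z_0/\Gamma_0\dashrightarrow R_{5,1},\quad(k,L)\mapsto(C,\eta,p)$$
*are birational.*

*Proof.* In view of the dimensions it suffices to prove generic injectivity. In the cuspidal case $(C,\eta,p)$ determines $(C_0,\eta_0)$. So suppose that general points $(k,L)$ and $(k',L')$ give isomorphic pairs $(C_0,\eta_0)$.

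The exceptional line of $\Sigma$ is the span of $p+q$. The quadrics containing $C$ and this line form a pencil, whose base locus is $\Sigma$. Thus an isomorphism of the curves $C_0$ extends to an automorphism of $S$. After applying an element of $S_5$, we may assume that $C_0(L)=C_0(L')$ and $N\simeq N'$.

We have $H^1(\mathcal O(-\varphi_j))=0$, and $H^0(\mathcal O(\varphi_i-\varphi_j))=0$ for $i\ne j$. So (3.1) shows that $\operatorname{Hom}(\mathcal O(\varphi_j),N^*)$ is one-dimensional. The subspace $L$ is the kernel of the map $V\to H^0(N^*)$ induced by (3.1). Therefore $L'=dL$, where $d$ acts on each $V_j$ by a nonzero scalar.

Both $L$ and $dL$ are Lagrangian, so $d^2L\subset L^\perp=L$. The components of $k$ in the eigenspaces of $d^2$ are then nonzero vectors of $L\cap F_y$. This intersection is a line, so $d^2$ is a scalar and $d\in\Gamma_0$. Finally, $k'$ spans $L'\cap F_y=\langle dk\rangle$. ∎

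Let $\tilde C_0\to C_0$ and $\tilde C\to C$ be the étale double covers given by $\eta_0$ and $\eta$. Let $\iota$ be the covering involution, and $P\subset J\tilde C$ the Prym variety. By (3.2), $\operatorname{Lie}P=L/\langle k\rangle$.

The tautological section of the pull-back of $\eta_0$ is an $L$-valued anti-invariant section $\psi$ of $K_{\tilde C_0}$. It takes values in $N$ and has no zeros. Fix a section of $-2K_S$ with divisor $C_0$, and write it in local coordinates as $\Delta(t,u)(\partial_t\wedge\partial_u)^2$. The trivialization of $\eta_0^{2}$ given by Lemma 3.1(2) and adjunction yields
$$\psi=\frac{w\,dt}{\Delta_u},\qquad\text{where }w\in N\text{ and }\delta_w=d\Delta.\tag{3.3}$$

The reduction $\bar\psi$ of $\psi$ modulo $k$ is holomorphic on $\tilde C$. Its components form a basis of the anti-invariant holomorphic forms. Since $C$ is not hyperelliptic, $|K_C\otimes\eta|$ has no base points, so $\bar\psi$ has no zeros. The Prym-canonical map of $(C,\eta)$ sends a point $x\neq y$ to the image of $N_x$ in $L/\langle k\rangle$.

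In the nodal case let $\tilde p,\tilde q\in\tilde C$ be the two branches of one node of $\tilde C_0$, and put
$$a=(1-\iota)(\tilde p-\tilde q)\in P.$$
This point is well defined up to sign. In the cuspidal case, Lemma 3.1(3) shows that the Prym-canonical image of $p$ is the line $\Lambda/\langle k\rangle$, where $\Lambda=L\cap T_k$. We obtain rational maps
$$\Phi:Z\dashrightarrow X_4,\quad(k,L)\mapsto(P,a),\qquad\quad\Phi_0:Z_0\dashrightarrow E_4,\quad(k,L)\mapsto(P,\Lambda/\langle k\rangle).$$
Both are $\Gamma_0$-invariant and defined over $\mathbb Q$.

**§4.** The purpose of this section is to show that $\Phi$ and $\Phi_0$ are $\Gamma$-invariant. We need the tetragonal construction in the following form ([6, §2.5], [3, §12.8]).

**Proposition 4.1** (Donagi). *Let $\tilde C\to C$ be a connected étale double cover with Prym variety $P$, and let $f:C\to\mathbb P^1$ be a simply branched map of degree 4. The effective divisors $D$ on $\tilde C$ whose images are fibres of $f$ form two smooth connected curves. Two such divisors over the same general point of $\mathbb P^1$ lie on the same curve if and only if they differ in an even number of points.*

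*Let $\tilde C'$ be either of the two curves. Then $\iota$ acts freely on $\tilde C'$, and $C'=\tilde C'/\iota$ has the same genus as $C$. If $P'$ is the Prym variety of $\tilde C'\to C'$, there is an isomorphism of principally polarized abelian varieties $\phi:P'\to P$ with*
$$\phi\big((1-\iota)(D_1-D_2)\big)=[D_1-D_2].\tag{4.1}$$
*On the left $D_1,D_2$ are points of $\tilde C'$, and on the right they are divisors on $\tilde C$.*

Put $V'=V_1\oplus\dots\oplus V_4$ and $F'_x=F_x\cap V'$. Fix a general line $t\subset V_0$, and write the conic $Q_t=f_0^{-1}(t)$ as $\mathbb PU_t$ for a symplectic plane $(U_t,\omega_t)$. The maps $f_1,\dots,f_4$ restrict to isomorphisms on $Q_t$. Lifting them to linear maps, we get
$$V'=U_t\otimes W,\qquad\omega|_{V'}=\omega_t\otimes b,\qquad F'_{x}=e\otimes W\quad\text{for }x=\langle e\rangle\in Q_t.$$
Here $W=\mathbb C^4$, and $b$ is a nondegenerate diagonal symmetric form.

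Choose a basis $e_1,e_2$ of $U_t$ with $\omega_t(e_1,e_2)=1$, and parametrize $Q_t$ by $e_1+ue_2$. For $w=w_0+(e_1+ue_2)\otimes\kappa$ with $w_0\in t$ we have
$$\delta_w(\partial_u)=b(\kappa,\kappa).\tag{4.2}$$

Write $W=U'\otimes U''$ so that the $b$-isotropic vectors are the decomposable ones. Let $B_t\subset U_t\otimes U'\otimes U''$ be the cone over the Segre variety $(\mathbb P^1)^3$. The fibres of its three projections span three families of 4-dimensional subspaces:
$$e\otimes U'\otimes U'',\qquad U_t\otimes e'\otimes U'',\qquad U_t\otimes U'\otimes e''.\tag{4.3}$$
Let $\hat Y_t=\{k\in\hat Y:k_0\in t\}$, and let $\sigma\in\Gamma_0$ be the change of sign of $V_4$.

**Lemma 4.2.** *The projection $\hat Y_t\to V'$ is an étale map to $B_t$. The three families (4.3) are the families $\{\gamma F'_x\}_{x\in Q_t}$ for $\gamma=1,\tau,\sigma\tau$.*

*Proof.* By (4.2), the vertical part of the equation $\delta_k=0$ says that the $V'$-component of $k$ lies in $B_t$. The remaining part determines $k_0\ne0$ up to sign. This proves the first assertion.

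Since $\tau$ preserves $Y$ and is the identity on $V_0$, it preserves $B_t$. It therefore permutes the three families. The first family is $\{F'_x\}$.

Suppose that $\tau F'_x=F'_{x'}$ for a general $x$. All entries of $H$ are nonzero, so the line $f_1(x')\subset U$ would contain both $v_1$ and $v_2$. This is impossible, because $\omega_U(v_1,v_2)=(34)\big((42)-(13)\big)\neq0$. Thus $\tau$ takes the first family to another one. Finally, $\sigma$ acts through a reflection of $W$, so it interchanges the second and third families. ∎

Let $(k,L)$ be a general point of $Z$ or $Z_0$, and let $\gamma\in\{\tau,\sigma\tau\}$. We mark with a superscript $\gamma$ the objects attached to $\gamma^{-1}(k,L)$. We transport their vectors by $\gamma$. Thus $C_0^\gamma$ is the locus where $L\cap\gamma F_x\neq0$, the form $\psi^\gamma$ takes values in these lines, and $\operatorname{Lie}P^\gamma=L/\langle k\rangle$.

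**Lemma 4.3.** *There is an isomorphism of principally polarized abelian varieties $\phi:P^\gamma\to P$ that acts on $L/\langle k\rangle$ by a scalar. In the nodal case $\phi(a^\gamma)=\pm a$.*

*Proof.* We apply Proposition 4.1 to $f_0:C\to\mathbb PV_0$, after checking its branching. Put $t_0=f_0(y)$. By Lemma 3.2, the triple $(C,f_0,t_0)$ determines $(k,L)$ up to finitely many choices. A cover of degree 4 and genus 5 has at most 16 branch points, and covers with $m$ branch points depend on $m-3$ parameters. In the cuspidal case $t_0$ is a branch point, so $\dim Z_0=13$ forces $m=16$. In the nodal case $\dim Z=14$ forces $m=16$, and also forces $t_0$ not to be a branch point. In both cases the branching is simple.

Let $t$ be general; we also write $t$ for a local coordinate on $\mathbb PV_0$. We may assume that the four points of $C_0\cap Q_t$ have finite coordinates $u_1,\dots,u_4$. At the points of $\tilde C$ above them, $\psi$ takes the values $\pm w_j\,dt$. Write the $V'$-component of $w_j$ as $(e_1+u_je_2)\otimes\kappa_j$. Since $L$ is Lagrangian, and by (3.3) and (4.2),
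$$b(\kappa_i,\kappa_j)=0\quad(i\neq j),\qquad b(\kappa_j,\kappa_j)=1/\Delta_u(u_j).$$
In particular the $\kappa_j$ form a basis of $W$.

A divisor $D$ over $t$ is a choice of signs $\varepsilon_j$. Put $w_D=\sum\varepsilon_jw_j\in L$. Its $V'$-component is
$$e_1\otimes\sum\varepsilon_j\kappa_j+e_2\otimes\sum\varepsilon_ju_j\kappa_j.$$
On $Q_t$ the function $\Delta$ is a quartic polynomial in $u$ with roots $u_j$. Hence
$$\sum_j\frac{u_j^n}{\Delta_u(u_j)}=0\qquad(n=0,1,2).$$
This says that $\sum\varepsilon_j\kappa_j$ and $\sum\varepsilon_ju_j\kappa_j$ span a totally isotropic plane in $W$. So the $V'$-component of $w_D$ lies in a member of the second or third family (4.3). Changing one sign is a reflection of $W$, and it changes the family.

By Lemma 4.2 we can therefore choose the curve $\tilde C'$ of Proposition 4.1 so that
$$w_D\in L\cap\gamma F_x\quad\text{for some }x=x(D)\in Q_t$$
for general $D\in\tilde C'$. Up to sign there are four vectors $w_D$ over $t$, and they are linearly independent. By Lemma 3.1(1) they give four distinct points $x$. So $D\mapsto x(D)$ is an isomorphism $C'\simeq C^\gamma$.

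The form $\psi'=w_D\,dt$ on $\tilde C'$ is the trace of $\psi$. Its reduction $\bar\psi'$ modulo $k$ is the differential of the map $D\mapsto[D]$, with values in $\operatorname{Lie}P=L/\langle k\rangle$. By (4.1), up to a constant it is $d\phi$ applied to the differential of the Abel–Prym map of $\tilde C'$.

Let $\eta'$ define the cover $\tilde C'\to C'$. We see that the Prym-canonical map of $(C',\eta')$, followed by $d\phi$, sends $x$ to the image of $L\cap\gamma F_x$ in $L/\langle k\rangle$. This is also the Prym-canonical map of $(C^\gamma,\eta^\gamma)$. Neither linear system has base points, so $\eta'=\eta^\gamma$, and we may identify $\tilde C'$ with $\tilde C^\gamma$.

The ratio $\psi'/\psi^\gamma$ is a rational function. It has no zeros or poles, since $\bar\psi'$ and $\bar\psi^\gamma$ have none. So it is constant, and $d\phi$ is a scalar.

It remains to compare the points $a$. In the nodal case $\psi$ has simple poles, with a residue $\rho\ne0$ at $\tilde p$ and $\iota\tilde q$, and residue $-\rho$ at $\tilde q$ and $\iota\tilde p$. Choose
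$$D_1=\tilde p+\iota\tilde q+r+r'\in\tilde C'$$
over $t_0$. The form $\psi'$ has residue $2\rho$ at $D_1$. It has residue $-2\rho$ at exactly two points of $\tilde C'$, namely $\iota D_1$ and
$$D_2=\iota\tilde p+\tilde q+r+r'.$$
The two branches of a node of $\tilde C_0^\gamma$ have opposite residues and lie over distinct points of $C^\gamma$. So $D_1$ and $D_2$ are the branches of a node, and $a^\gamma=\pm(1-\iota)(D_1-D_2)$. Now (4.1) gives $\phi(a^\gamma)=\pm[D_1-D_2]=\pm a$. ∎

The plane $\Lambda=L\cap T_k$ does not depend on $\gamma$. Lemma 4.3 with $\gamma=\tau$ therefore gives the following.

**Corollary 4.4.** *The maps $\Phi$ and $\Phi_0$ are $\Gamma$-invariant.*

**§5.** We turn to the proof of Theorem 0.3.

**Lemma 5.1.** *The map $\Phi_0$ is dominant.*

*Proof.* Let $I\subset E_4$ be the closure of its image. By Lemma 3.2, $I$ contains the Prym-canonical curve of every Prym curve of genus 5. The Prym map $R_5\to A_4$ is dominant [2, Theorem 6.5], so $I$ dominates $A_4$.

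Take a general point $(k,L)\in Z_0$. The fibre $I_P\subset\mathbb P(L/\langle k\rangle)$ is smooth at the point $\Lambda/\langle k\rangle$. By Lemma 4.3 it contains three Prym-canonical curves through this point, one for each $\gamma=1,\tau,\sigma\tau$. We show that their tangent directions are independent.

Let $y_\gamma$ be the point with $k\in\gamma F_{y_\gamma}$, and put $\Pi_\gamma=T_k\cap\gamma F_{y_\gamma}$. By Lemma 3.1(3), the tangent direction of the $\gamma$-th curve is given by a nonzero element of $L/\Lambda$. This element has a representative $\mu_\gamma\in T_k+\gamma F_{y_\gamma}$, which is orthogonal to $\Pi_\gamma$.

Let $T'\subset T_k$ be the tangent space to $\hat Y_t$, where $t=\langle k_0\rangle$. By Lemma 4.2, $T'/\langle k\rangle$ is a tangent space of $(\mathbb P^1)^3$, and the $\Pi_\gamma/\langle k\rangle$ are its three coordinate planes. Since $\Lambda$ is general, $T'/\langle k\rangle\simeq T_k/\Lambda$. The form $\omega$ identifies $L/\Lambda$ with the dual of $T_k/\Lambda$. Under this identification the $\mu_\gamma$ are equations of the three coordinate planes, so they form a basis of $L/\Lambda$.

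Hence $\dim I_P=3$ and $I=E_4$. ∎

Let $\tilde X_4$ be the coarse space of the blow-up of the universal abelian variety along its zero section. It is normal and birational to $X_4$. Its exceptional divisor is birational to $E_4$.

**Lemma 5.2.** *As a map to $\tilde X_4$, the map $\Phi$ is defined at the generic point of $Z_0$ and restricts there to $\Phi_0$. In particular, $\Phi$ is dominant.*

*Proof.* Near a general point of $Z_0$ in $Z$, the pairs $(C,\eta)$ form a smooth family, and their Prym varieties form an abelian scheme. After a local finite base change, $\tilde p$ and $\tilde q$ are sections. They coincide exactly over $Z_0$, where the node of $\tilde C_0$ becomes a cusp.

In terms of a local parameter $s$ on $\tilde C$, the logarithm of $a$ is a constant multiple of
$$\int_{\tilde q}^{\tilde p}\bar\psi=\big(s(\tilde p)-s(\tilde q)\big)\,h.$$
Here $h$ is holomorphic, and over $Z_0$ it equals $(\bar\psi/ds)(\tilde p)$. This is a nonzero vector of $\Lambda/\langle k\rangle$, which proves the first assertion.

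By Lemma 5.1 the closure of the image of $\Phi$ contains the exceptional divisor. It is irreducible, and it is not contained in that divisor because $a\ne0$ near $Z_0$ and off $Z_0$. So it is all of $\tilde X_4$. ∎

We use twice the following standard fact. Suppose that a dominant rational map of degree $n$ between normal varieties is defined at the generic point of a prime divisor, and maps this divisor dominantly to a prime divisor. Then the restriction has degree at most $n$. This is the bound for the residue degree of an extension of a discrete valuation.

*Proof of Theorem 0.3.* The Prym map $R_6\to A_5$ has degree 27 [7]. It extends to the generic point of $\Delta'_0$ as a map to Mumford's partial compactification. There it sends $(C_0,\eta_0)$ to the boundary point $(P,a)\in X_4$; see [10, §2].

By Lemma 5.2 the resulting map $R'\dashrightarrow X_4$ is dominant, so its degree is at most 27. Lemmas 3.2 and 2.2 give
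$$\deg\Phi\le27\cdot1920=|\Gamma|.$$
Lemmas 5.1 and 5.2 then give $\deg\Phi_0\le\deg\Phi\le|\Gamma|$.

On the other hand, $\Phi$ and $\Phi_0$ are $\Gamma$-invariant by Corollary 4.4. The group $\Gamma$ acts faithfully on $Z$ and on $Z_0$, because it does so on $Y$. Therefore the induced maps $Z/\Gamma\dashrightarrow X_4$ and $Z_0/\Gamma\dashrightarrow E_4$ are birational. They are defined over $\mathbb Q$. ∎

*Proof of Corollary 0.2.* Let $\mathscr T\to\mathscr A_4$ be the vector bundle with fibres $\operatorname{Lie}A$. Its general point has no automorphisms, since $\operatorname{Aut}A=\{\pm1\}$ acts freely on nonzero tangent vectors. A dense open substack of $\mathscr T$ is thus a torsor under $\mathbb G_m/\mu_2\simeq\mathbb G_m$ over an open subset of $E_4$. By Hilbert's Theorem 90, $\mathscr T$ is birational to $E_4\times\mathbb G_m$. This proves (1).

Weak approximation is a birational invariant of smooth irreducible stacks [13, §4.2], so it holds for $\mathscr T$. The projection to $\mathscr A_4$ is continuous and surjective on points over each completion of $K$. This proves (2).

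The stack $\mathscr A_4$ is smooth over $\mathbb Z$. Hence (3) follows from (2) and Hensel's lemma, as shown in [13, §4.2]. ∎

**§6.** It remains to prove Lemma 3.1.

Fix a general $k$. In the case of $Z$ put $\Lambda=\langle k\rangle$. In the case of $Z_0$ put $\Lambda=\langle k,\nu\rangle$, with $\nu\in T_k$ general. In both cases $L$ is a general Lagrangian subspace containing $\Lambda$. We have $\Lambda\cap F_y=\langle k\rangle$, so reduction modulo $\Lambda$ shows that
$$L\cap F_y=\langle k\rangle,\qquad L\cap T_k=\Lambda.$$

**Lemma 6.1.** *$\Lambda\cap F_x=0$ for all $x\ne y$.*

*Proof.* The vector $k$ determines $y$, so only the case of $Z_0$ needs proof.

Let $w\in T_k$ project to $\xi\in T_yS$. Then $\omega_i(k_i,w_i)=\delta_{k_i}(\xi)$. For $w\in\Lambda\setminus\langle k\rangle$ these five numbers are nonzero. Suppose in addition that $w\in F_x$. Then $f_i(x)\neq f_i(y)$, and $w_i$ is the unique vector on the line $f_i(x)$ whose pairing with $k_i$ is $\delta_{k_i}(\xi)$. Denote the vector so defined by $w(x,\xi)$.

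If the lemma failed for general $\nu$, the points $\langle w(x,\xi)\rangle$ lying in $\mathbb PT_k$ would form a set of dimension at least 3. The variety $S\times\mathbb PT_yS$ is irreducible of dimension 3. Hence $w(x,\xi)$ would lie in $T_k$ whenever it is defined.

Now let $x$ tend to a general point of the conic $f_0^{-1}(f_0(y))$. The component $w_0$ tends to infinity in the direction of $k_0$, while the other components stay bounded. So $k_0\in T_k$. This contradicts (1.2), since $\delta_{k_0}\ne0$. ∎

*Proof of Lemma 3.1.* By Lemma 6.1, for $x\neq y$ the image of $F_x\cap\Lambda^\perp$ in $\Lambda^\perp/\Lambda$ is a Lagrangian subspace that depends regularly on $x$. We get a morphism from $S\setminus\{y\}$ to the Lagrangian Grassmannian of $\Lambda^\perp/\Lambda$. The scheme $C_0\setminus\{y\}$ is the preimage of the Schubert divisor of subspaces meeting $L/\Lambda$.

This divisor is smooth outside the locus where the intersection has dimension at least 2, and that locus has codimension 3. By Kleiman's transversality theorem, $C_0$ is smooth away from $y$, and $\dim L\cap F_x\le1$ everywhere.

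*Local equation.* Fix $x_0\in C_0$ and a generator $w^0$ of $L\cap F_{x_0}$. Choose a Lagrangian complement to $L$ that is transversal to $F_{x_0}$, and identify it with $L^*$. Near $x_0$ the space $F_x$ is the graph of a symmetric map $m(x):L\to L^*$. Put
$$G(x,w)=\tfrac12m(x)(w,w).$$
The vector of $F_x$ over $w\in L$ is $w+\partial_wG$, and its covector $\delta$ is $2\partial_xG$.

Write $L=\langle w^0\rangle\oplus L_1$, and let $G_1$ be the restriction of $G$ to $w\in w^0+L_1$. The form $m(x_0)$ is nondegenerate on $L_1$. So $G_1(x,\cdot)$ has a unique critical point $w(x)$. Its critical value $g(x)$ satisfies
$$2g=\det m/\det(m|_{L_1}).$$
Thus $g$ is a local equation of $C_0$, and $G_1$ is the sum of $g$ and a nondegenerate quadratic form in $w-w(x)$. On $C_0$ the vector $w(x)$ generates $L\cap F_x$, and $\delta_{w(x)}=2\,dg$. This proves (2).

*The singular point.* Take $x_0=y$ and $w^0=k$. In the case of $Z_0$ choose $L_1\ni\nu$. Near $k$,
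$$\hat Y=\{w+\partial_wG:\partial_xG=0\}.$$
So $(y,k)$ is a critical point of $G$. The map $(\xi,\dot w)\mapsto\dot w$ identifies the kernel of the Hessian of $G$ with $L\cap T_k$. This kernel contains $(0,k)$. Hence the kernels of the Hessians of $G_1$ and of $g$ are isomorphic to $\Lambda\cap L_1$. In the case of $Z$ they are zero, and $y$ is a node.

In the case of $Z_0$, the kernel for $G_1$ is spanned by a vector $(\xi,\nu)$ with $dw(\xi)=\nu$, and the kernel for $g$ is spanned by $\xi$. The point $y$ is an ordinary cusp provided that $G_1$ has a nonzero cubic term along a curve tangent to $(\xi,\nu)$.

Take a curve $c(z)=\bar w(z)+w^*(z)$ in $\hat Y$, with $\bar w(z)\in k+L_1$, $w^*(z)\in L^*$, $c(0)=k$ and $c'(0)=\nu$. Along it $\partial_xG=0$ and $w^*(z)=O(z^2)$. Therefore
$$\frac{dG}{dz}=\langle w^*(z),\bar w'(z)\rangle=\tfrac12\,\omega\big(c'(0),c''(0)\big)\,z^2+O(z^3).$$

As a function of $\nu\in T_k$, the number $\omega(c'(0),c''(0))$ is a cubic form. If the Lagrangian variety $\hat Y$ is written locally as the graph of the differential of a function, this cubic form is given by the third derivatives of that function. If it vanished for general $k$, then $\hat Y$ would be open in a linear subspace of dimension 5. But $\hat Y$ spans $V$. So the cubic term is nonzero for general $\nu$, and (1) is proved.

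*The expansion at the cusp.* Up to a constant rescaling of $s$, the cusp is parametrized by
$$x(s)=y+s^2\xi+s^3\xi'+O(s^4),$$
where $\xi,\xi'$ is a basis of $T_yS$. Hence
$$w(x(s))=k+s^2\nu+s^3\mu+O(s^4),\qquad\mu=dw(\xi')\in L_1.$$

The map $x\mapsto w(x)+m(x)w(x)$ is a local section of $F^\circ\to S^\circ$. The covector $m(x)w(x)$ vanishes on $L_1$ and takes the value $2g(x)$ on $k$. It therefore has zero differential at $y$, and the differential of the section at $y$ is $dw$. It follows that $dw$ is injective, so $k,\nu,\mu$ are linearly independent. It also follows that $\mu\in T_kF^\circ$, which equals $T_k+F_y$ by (1.2). This proves (3). ∎
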